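\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ind}{ind}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
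\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fM}{\mathfrak{M}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\begin{document}

\title{The Hasse norm principle for nilpotent extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a number field and $G$ a transitive nilpotent permutation group. We give an asymptotic formula for the number of $G$-extensions of $k$ of bounded discriminant which fail the Hasse norm principle, and we decide when they have positive density. More generally, we find the distribution of the Tate--Shafarevich group for the tori attached to any $G$-lattice. The proofs rest on a counting theorem with local conditions at all places, and use the recently obtained zero-free half-plane for Dedekind zeta functions.
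\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The problem}
An extension of number fields $K/k$ satisfies the \emph{Hasse norm principle} if every element of $k^*$ which is a local norm from $K$ at all places is a global norm. How often does this fail, as $K$ runs over the extensions with a given Galois group $G$, ordered by discriminant?

For abelian $G$, Frei, Loughran and Newton \cite{HNP,Corr} showed that a positive proportion fail exactly when $G/G[p]$ is not cyclic, where $p$ is the least prime dividing $|G|$. Koymans and Rome \cite{KR2} proved that the proportion has a limit. Over $\QQ$, Rome \cite{Rome} counted the biquadratic failures, and Koymans and Rome \cite{KR1} treated further abelian groups. The latter paper also counts, for every abelian $G$, the extensions of $\QQ$ whose norm one torus has weak approximation.

For non-abelian groups, the recent account in \cite{DNTW} lists only the $D_4$-octic fields \cite{Mac} and the groups $S_4$ and $S_5$ \cite{NV}. That paper adds the $A_4$-quartic function fields. There are two difficulties. The first is to count $G$-extensions at all; for nilpotent groups there are bounds and special cases, see \cite{KM,KP,AB}. The second is that failure of the principle restricts the decomposition group at \emph{every} ramified prime. Such conditions can change the power of the logarithm, so they cannot be reached as a limit of finitely many conditions. The correction in \cite{Corr} concerns a passage to the limit of this kind.

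In this paper we answer the question for all nilpotent groups, in all transitive representations and over all number fields.

\subsection{The results}
Let $k$ be a number field and $G\subseteq S_n$ a non-trivial transitive nilpotent group. A \emph{$G$-extension} is a continuous surjection $\varphi\colon\Gal(\bar k/k)\to G$. It defines a field $K_\varphi$ of degree $n$, and we write $\Delta(\varphi)$ for the norm of the discriminant of $K_\varphi/k$. For a place $v$, let $\varphi_v$ be the restriction of $\varphi$ to a decomposition group, and let $q_v$ be the norm of $v$ if $v$ is finite.

Let $\ind(g)$ be $n$ minus the number of orbits of $g$. Put
\[
a=\min_{g\neq1}\ind(g),\qquad \cC=\{g\in G:\ind(g)=a\}.
\]
The elements of $\cC$ all have the same prime order $p$. Indeed, passing to a power of smaller order lowers the index. Moreover, the action of $G$ is a product of actions of its Sylow subgroups, so an element $g$ of prime order $\ell$ has $\ind(g)/n\in\ZZ[1/\ell]\cap(0,1)$. Let $P$ be the Sylow $p$-subgroup of $G$, write $x_P$ for the $P$-component of $x\in G$, and put $d=[k(\mu_p):k]$.

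A $G$-lattice $M$ and a $G$-extension $\varphi$ define a $k$-torus $T_\varphi$ with character lattice $M$. Put
\begin{align*}
\Sha_\omega(M)&=\ker\Big(\HH^2(G,M)\to\prod_{g\in G}\HH^2(\langle g\rangle,M)\Big),\\
\Sha_\varphi(M)&=\ker\Big(\HH^2(G,M)\to\prod_{v}\HH^2(\im\varphi_v,M)\Big)\subseteq\Sha_\omega(M).
\end{align*}
By theorems of Tate and Voskresenski\u{\i} \cite[\S11]{Vos}, the Tate--Shafarevich group of $T_\varphi$ is dual to $\Sha_\varphi(M)$, and $T_\varphi$ has weak approximation if and only if $\Sha_\varphi(M)=\Sha_\omega(M)$. The lattice $M_0=\ZZ^n/\ZZ(1,\dots,1)$ gives the norm one torus of $K_\varphi/k$. The Hasse norm principle holds for $K_\varphi/k$ if and only if $\Sha_\varphi(M_0)=0$.

For a subgroup $B\subseteq\Sha_\omega(M)$, define
\[
b(B)=\frac{\#\{(g,x)\in\cC\times G:\ gx=xg,\ B\text{ restricts to }0\text{ on }\langle g,x\rangle\}}{d\,|G|}.
\]
If $\Sha_\omega(M_0)=0$, then the Hasse norm principle and weak approximation always hold. The remaining case is our main result.

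\begin{theorem}\label{thm:HNP}
Suppose that $\Sha_\omega(M_0)\neq0$. Let $b_1$ be the maximum of $b(B)$ over the non-zero subgroups $B\subseteq\Sha_\omega(M_0)$, and let $b_2=b(\Sha_\omega(M_0))$. There are $c_1,c_2>0$ such that, as $X\to\infty$, the following hold for the $G$-extensions $\varphi$ of $k$ with $\Delta(\varphi)\leq X$.
\begin{enumerate}
\item The number which fail the Hasse norm principle is asymptotic to
\[c_1X^{1/a}(\log X)^{b_1-1}.\]
\item The number whose norm one torus has weak approximation is asymptotic to
\[c_2X^{1/a}(\log X)^{b_2-1}.\]
\item The proportion which fail the Hasse norm principle has a limit. The limit is $0$ if and only if every non-zero class in $\Sha_\omega(M_0)$ remains non-zero on some abelian subgroup $\langle g,x\rangle$ with $g\in\cC$. It is $1$ only if all $G$-extensions of $k$ fail the principle.
\end{enumerate}
\end{theorem}

In fact, we can count the extensions with any given obstruction, for any lattice.

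\begin{theorem}\label{thm:tori}
Let $M$ be a $G$-lattice and $B\subseteq\Sha_\omega(M)$ a subgroup. If $\Sha_\varphi(M)=B$ for at least one $G$-extension $\varphi$ of $k$, then there is $c_B>0$ such that
\[
\#\{\varphi:\Delta(\varphi)\leq X,\ \Sha_\varphi(M)=B\}\sim c_BX^{1/a}(\log X)^{b(B)-1}.
\]
\end{theorem}

For Galois extensions the criterion takes a simple form. Commuting elements $g,x\in G$ define a homomorphism $\ZZ^2\to G$, and hence a class $g\wedge x$ in the Schur multiplier $\HH_2(G,\ZZ)$.

\begin{corollary}\label{cor:galois}
Let $G$ be a non-trivial finite nilpotent group and $p$ the least prime dividing $|G|$. Order the Galois extensions of $k$ with group $G$ by discriminant. The Hasse norm principle holds for $100\%$ of them if and only if $\HH_2(G,\ZZ)$ is generated by the classes $g\wedge x$ with $g^p=1$. Weak approximation holds for a positive proportion of their norm one tori if and only if all these classes vanish.
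\end{corollary}

\begin{example}
Take $k=\QQ$ and let $G$ act regularly. The total number of $G$-extensions has order $X^{1/a}(\log X)^{b(0)-1}$, by \eqref{eq:contains} below.
\begin{enumerate}
\item If $G$ is dihedral of order $2^m\geq4$, then $b(0)=3$ and $b_1=3/2$. For $m=2$ this is the order of growth found in \cite{Rome}.
\item If $G$ is the Heisenberg group of odd order $p^3$, then $b(0)=p+2$ and $b_1=2+1/p$.
\item If $G=Q_8\times\ZZ/4\ZZ$, then $\HH_2(G,\ZZ)=(\ZZ/2\ZZ)^2$, and $g\wedge x=0$ whenever $g^2=1$. So a positive proportion fail the Hasse norm principle.
\end{enumerate}
\end{example}

All of this follows from one counting theorem. Let $\cL$ be a set of commuting pairs $(g,x)\in\cC\times P$. Assume that $\cL$ contains $\cC\times\{1\}$, and that it is stable under conjugation and under $(g,x)\mapsto(g^i,xg^j)$ for $p\nmid i$. Put $b_\cL=|\cL|/(d|P|)$.

\begin{theorem}\label{thm:count}
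For each place $v$ of $k$, let $\Lambda_v$ be a set of continuous homomorphisms $\Gal(\bar k_v/k_v)\to G$, stable under conjugation. Assume the following for all but finitely many $v$.
\begin{enumerate}
\item The set $\Lambda_v$ contains the unramified homomorphisms.
\item A homomorphism $\varphi_v$ which maps inertia onto $\langle g\rangle$, with $g\in\cC$, lies in $\Lambda_v$ if and only if $(g,\varphi_v(\Frob_v)_P)\in\cL$.
\end{enumerate}
Let $N(X)$ be the number of $G$-extensions $\varphi$ with $\Delta(\varphi)\leq X$ and $\varphi_v\in\Lambda_v$ for all $v$. Then either $N(X)=0$ for all $X$, or
\[
N(X)\sim cX^{1/a}(\log X)^{b_\cL-1}\quad\text{for some }c>0.
\]
\end{theorem}

With no conditions imposed, this is the formula conjectured by Malle for $G$, which supplies the denominator in our proportions.

\subsection{Proof of Theorem \ref{thm:tori}}
Let $B\subseteq\Sha_\omega(M)$ be any subgroup. Let $\Lambda_v$ consist of the $\varphi_v$ such that $B$ restricts to $0$ on $\im\varphi_v$. It contains the unramified homomorphisms. Suppose that $\varphi_v$ maps inertia onto $\langle g\rangle$, with $g\in\cC$, and maps $\Frob_v$ to $x$. As $G$ is nilpotent, $x$ commutes with $g$. The Sylow subgroups of $\langle g,x\rangle$ other than $\langle g,x_P\rangle$ are cyclic, so $B$ vanishes on $\langle g,x\rangle$ if and only if it vanishes on $\langle g,x_P\rangle$. Thus Theorem \ref{thm:count} applies, with $b_\cL=b(B)$.

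Shafarevich's construction gives a $G$-extension of $k$ all of whose decomposition groups are cyclic; see \cite[Theorem 9.6.7]{NSW} and \cite{Sonn}. It satisfies all the conditions. Hence, for some $c_B'>0$,
\begin{equation}\label{eq:contains}
\#\{\varphi:\Delta(\varphi)\leq X,\ B\subseteq\Sha_\varphi(M)\}\sim c_B'X^{1/a}(\log X)^{b(B)-1}.
\end{equation}
We have $b(B')\leq b(B)$ for $B'\supseteq B$. By M\"obius inversion, the number of $\varphi$ with $\Sha_\varphi(M)=B$ is therefore $(c_B+o(1))X^{1/a}(\log X)^{b(B)-1}$, with $c_B\geq0$.

Suppose that $\Sha_{\varphi^0}(M)=B$. Choose finitely many places whose decomposition groups in $\varphi^0$ already cut out $B$. At these places, replace $\Lambda_v$ by the conjugacy class of $\varphi^0_v$. Every $\varphi$ satisfying the new conditions has $\Sha_\varphi(M)=B$, so $c_B>0$ by Theorem \ref{thm:count}.\qed

\subsection{Proof of Theorem \ref{thm:HNP} and Corollary \ref{cor:galois}}
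Take $M=M_0$. Part (1) follows by summing Theorem \ref{thm:tori} over $B\neq0$; the constant is positive by \eqref{eq:contains}. Part (2) is \eqref{eq:contains} for $B=\Sha_\omega(M_0)$. The case $B=0$ of \eqref{eq:contains} counts all $G$-extensions. So the limit in (3) exists, and it vanishes if and only if $b_1<b(0)$, which is the stated criterion. The last assertion is Theorem \ref{thm:tori} for $B=0$.

In the regular representation, $\cC$ is the set of elements of least prime order. Moreover $\Sha_\omega(M_0)=\HH^3(G,\ZZ)$ is dual to $\HH_2(G,\ZZ)$. The corollary follows, since $g\wedge x$ generates $\HH_2(\langle g,x\rangle,\ZZ)$.\qed

\subsection{The method}
We use Koch's presentation of the maximal pro-$p$ Galois group of $k$ \cite{Koch}. As in the parametrisation of Koymans and Pagano \cite{KP}, an extension is then described by its inertia elements. The problem is to understand the Frobenius elements as words in the inertia generators. If $\mu_p\subset k$, we arrange that the reciprocity law becomes an exact equation in a free pro-$p$ group. We then prove that, once sufficiently many inertia generators are identified with each other, the Frobenius words are equidistributed among the solutions of this equation (Proposition \ref{prop:equi}). The model is suggested by the random braids of Boston and Ellenberg \cite{BE} and the random Heegaard splittings of Dunfield and Thurston \cite{DT}.

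The words contain terms which are non-linear in a single prime, like the spins of \cite{FIMR}. We remove these by the Cauchy--Schwarz inequality, one layer of the lower central series at a time. Eliminating such terms by comparing several tuples of primes is an idea familiar from Smith's work \cite{Smith}. The characters which appear in our main term play the part of the Brauer classes in the conjecture of Loughran and Santens \cite{LS}. We do not compare the leading constants.

One input, Theorem \ref{thm:QRH}, is taken from recent preprints. It is used only through Lemma \ref{lem:cheb}.

\section{Preliminaries}

\subsection{Sums over primes}
The following was proved by Cureton and Thorner \cite{CT}, building on \cite{OAI}. Liu \cite[Main theorem]{Liu} obtains a wider half-plane.

\begin{theorem}\label{thm:QRH}
For every number field $L$, we have $\zeta_L(s)\neq0$ for $\re s>31/32$.
\end{theorem}

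\begin{lemma}\label{lem:cheb}
Let $L/k$ be a Galois extension, unramified at the finite places outside a finite set $T$. Let $f$ be a class function on $\Gal(L/k)$ with $|f|\leq1$ and mean $m(f)$. For $x\geq2$,
\[
\sum_{v\notin T,\ q_v\leq x}f(\Frob_v)=m(f)\operatorname{Li}(x)+O_k\Big(x^{0.99}[L:k]^3\Big(1+\sum_{v\in T,\ v\nmid\infty}\log q_v\Big)\Big).
\]
\end{lemma}

\begin{proof}
Insert Theorem \ref{thm:QRH} into the explicit formula of Lagarias and Odlyzko \cite{LO}, as in their argument under the Riemann hypothesis, and use Hensel's bound for the discriminant of $L$. See also \cite{FSW}.
\end{proof}

We write $|\fn|$ for the norm of an ideal of $k$, and $\omega(\fn)$ for its number of prime factors. The next lemma is standard: part (1) is the elementary upper bound of \cite[Ch.~III.3]{Ten}, and part (2) is the Selberg--Delange method \cite[Ch.~II.5]{Ten} applied to Artin $L$-functions.

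\begin{lemma}\label{lem:mult}
Let $h$ be a multiplicative function supported on the squarefree ideals of $k$, with $|h(v)|\leq C$ for all $v$.
\begin{enumerate}
\item If $h\geq0$, then $\sum_{|\fn|\leq x}h(\fn)\ll_{k,C}\frac{x}{\log2x}\exp\big(\sum_{q_v\leq x}h(v)/q_v\big)$.
\item Suppose that $h(v)=f(\Frob_v)$ for almost all $v$, where $f$ is a class function of mean $m$ on a fixed finite Galois group. Then $\sum_{|\fn|\leq x}h(\fn)=(c+o(1))x(\log x)^{m-1}$ for some $c\in\CC$. If $h\geq0$ and $m>0$, then $c>0$.
\end{enumerate}
\end{lemma}

\subsection{Equations in free pro-$p$ groups}
Subgroups and ideals are closed, and tensor products are completed. Haar measures have mass $1$, and ``uniform'' refers to them. We write $[f,g]=fgf^{-1}g^{-1}$.

Let $F$ be a free pro-$p$ group, on a finite set or on a sequence converging to $1$. Let $\chi\colon F\to\ZZ_p^*$ be a character. For $f\in F$ and $g\in\ker\chi$, put
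\[
f*g=fg^{1/\chi(f)}f^{-1},\qquad[f,g]_\chi=(f*g)g^{-1}.
\]
If $A\subseteq\ker\chi$ is normal in $F$, then so is the subgroup $[F,A]_\chi$. An element $f$ acts on $A/[F,A]_\chi$ as the power $\chi(f)$. In particular, $\ker\chi$ centralises this quotient.

The map $\vartheta(f)=\chi(f)^{-1}f$ extends to an automorphism of $\Omega=\ZZ_p[[F]]$. Let $I$ be the image of the augmentation ideal under $\vartheta$, and let $\fM$ be the maximal ideal. Then $I$ is a free right $\Omega$-module, $I\cap\fM^2=I\fM$, and $f\mapsto\vartheta(f)-1$ identifies the Frattini quotient of $F$ with $I/I\fM$.

A \emph{word} $W(z)$ is an ordered product of factors in variables $z_\alpha\in F$. Each factor is either a pro-$p$ word with coefficients in $F$, or has the form $[z_j,\sigma_j]_\chi$, where $\sigma_j\in\ker\chi$ is a constant and $z_j$ occurs in no other factor. In the second case we call the index $j$ \emph{tame}. Infinitely many tame indices are allowed if $\sigma_j\to1$. We only consider points $z$ at which every factor lies in $\ker\chi$.

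Let $\partial_\alpha W(z)\in\Omega$ be the Fox derivatives, with exponents treated as constants. For normal $A\subseteq\ker\chi$ and $a_\alpha\in A$, they satisfy
\[
W((a_\alpha z_\alpha)_\alpha)\equiv\Big(\sum_\alpha\partial_\alpha W(z)\,a_\alpha\Big)W(z)\pmod{[A,A]}.
\]
Call $z$ \emph{regular} if the $\partial_\alpha W(z)$ generate $I$ as a right ideal.

A \emph{box} is a group $\fb=\prod_\alpha A_\alpha$, with each $A_\alpha$ normal in $F$, together with a normal subgroup $A\subseteq\ker\chi$. We require that $A_\alpha=A$ if $\alpha$ is not tame, and that $[A_j,\sigma_j]_\chi\subseteq A\subseteq A_j$ if $j$ is tame. Put
\[
\partial\fb=[F,A]_\chi\prod_{j\text{ tame}}[A_j,\sigma_j]_\chi.
\]
This is a normal subgroup of $F$.

\begin{lemma}\label{lem:sub}
Let $\fb$ be a box, and suppose that all points of $z\fb$ are regular. Then $W$ maps the uniform measure on $z\fb$ to the uniform measure on $W(z)\partial\fb$. In particular, $W(z\fb)=W(z)\partial\fb$.
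\end{lemma}

\begin{proof}
First suppose that all $A_\alpha=A$. We work in a finite quotient of $F$ and use induction on its order. If $[F,A]_\chi$ is trivial there, then $A$ is abelian and $IA=0$, so $W$ is constant on $z\fb$. Otherwise, let $E\subseteq A$ be minimal among the normal subgroups with $[F,E]_\chi\neq1$. It has a subgroup of index $p$ which is normal in $F$. By minimality this subgroup is central in $E$, so $E$ is abelian. On each coset of $\prod_\alpha E$, the map $W$ is therefore affine, and by regularity its linear part has image $IE=[F,E]_\chi$. So the distribution of $W$ is invariant under $[F,E]_\chi$. Now divide by this subgroup and apply the induction hypothesis.

In general, let $j$ be tame and $b\in A_j$. Then $(yb)*\sigma_j=y*([b,\sigma_j]_\chi\sigma_j)$, so
\begin{equation}\label{eq:tame}
[yb,\sigma_j]_\chi\equiv[b,\sigma_j]_\chi[y,\sigma_j]_\chi\pmod{[F,A]_\chi}.
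\end{equation}
Hence $b\mapsto W(zb)W(z)^{-1}$ is a homomorphism from $\fb$ onto $\partial\fb/[F,A]_\chi$. Combine this with the first case.
\end{proof}

\subsection{A random model}\label{sec:model}
Let $F_0$ be free pro-$p$ of finite rank, with a character $\chi$ and associated objects $\Omega_0$ and $I_0$. Let $W_0$ be a word in finitely many variables $(x_\alpha)_{\alpha\in\cA}$, and let $x^0$ be a regular point with $W_0(x^0)=1$. Put $w_\alpha=\partial_\alpha W_0(x^0)$.

Let $\cT$ be a finite set of \emph{types}. Form $F$ by adjoining free generators $\sigma_t$, $t\in\cT$, to $F_0$, and put $\chi(\sigma_t)=1$. Let $\cN$ be the normal closure of the $\sigma_t$, with lower central series $\cN=\gamma_1\supseteq\gamma_2\supseteq\cdots$. The group $\cN$ is free on the $F_0$-conjugates of the $\sigma_t$. Hence $V=\gamma_1/\gamma_2$ is the free $\Omega_0$-module on the $\sigma_t$, and $L_m=\gamma_m/\gamma_{m+1}$ is the part of degree $m$ of the free Lie algebra on $V$ over $\ZZ_p$.

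Let $J$ be a finite set with a surjection $t\colon J\to\cT$, and write $\sigma_j=\sigma_{t(j)}$. Let $W(x,y)$ be obtained by inserting factors $[y_j,\sigma_j]_\chi$, $j\in J$, anywhere among the factors of $W_0$. Let $g_j\in F_0$ be the product of the factors of $W_0(x^0)$ which precede the $j$th new factor. Put
\[
\cB=\{(x,y)\in F^\cA\times F^J:x\equiv x^0\bmod\cN\},\qquad\cX=\{z\in\cB:W(z)=1\}.
\]
Then $\cB$ is a coset of the box $\fb_0=\cN^\cA\times F^J$. All its points are regular. Indeed, the derivatives in the $y_j$ give the classes of the $\sigma_t$ in $I/I\fM$, up to sign, and the other derivatives reduce to the $w_\alpha$ modulo $\cN$.

For an open sub-box $\fb\subseteq\fb_0$, Lemma \ref{lem:sub} shows that $\partial\fb$ has finite index in $\partial\fb_0$. Define
\begin{equation}\label{eq:mu}
\mu(z\fb)=\begin{cases}[\partial\fb_0:\partial\fb]/[\fb_0:\fb]&\text{if }W(z)\in\partial\fb,\\0&\text{otherwise.}\end{cases}
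\end{equation}
By Lemma \ref{lem:sub} these values are compatible with shrinking $\fb$. As $W(x^0,1)=1$, they define a probability measure $\mu$ on $\cB$, supported on $\cX$. It is the uniform measure conditioned on $W=1$.

Let $U_i$ be the lower $p$-central series of $F$. Then $\fb_0\cap U_i$, formed coordinatewise, is a box, and $W(z)$ modulo $U_i$ depends only on $z$ modulo $U_i$. A function on $\cB$ has \emph{level} $i$ if it depends only on $z$ modulo $U_i$. For $m\geq1$ we also have the box
\[
\fg_m=\gamma_{m+1}^\cA\times\gamma_m^J,\qquad\text{with}\quad\partial\fg_m=\gamma_{m+1}.
\]
A function has \emph{degree at most $m$} if it takes equal values at any two points of $\cX$ which are congruent modulo $\fg_m$.

Modulo $\fg_1$, a point of $\cB$ is given by elements $y_j\in F_0$ and $D_\alpha=x_\alpha(x^0_\alpha)^{-1}\in V$. The equation $W=1$ becomes
\begin{equation}\label{eq:linear}
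\sum_\alpha w_\alpha D_\alpha+\sum_jg_j(\vartheta(y_j)-1)\sigma_j=0.
\end{equation}
It is soluble for every $y$, as the $w_\alpha$ generate $I_0$. So under $\mu$ the $y_j\in F_0$ are independent and uniform, and $D$ is uniform among the solutions of \eqref{eq:linear}.

\begin{lemma}\label{lem:cont}
A function of level $i$ and degree at most $m$ agrees on $\cX$ with a $\fg_m$-invariant function of level $i'$, where $i'$ depends only on $F_0,\chi,\cT,m$ and $i$.
\end{lemma}

\begin{proof}
The group $\partial(\fg_m\cap U_i)$ depends only on these data, and it is open in $\gamma_{m+1}$ by Lemma \ref{lem:sub}. Choose $i'\geq i$ such that it contains $\gamma_{m+1}\cap U_{i'}$. Suppose that $z,z'\in\cX$ and $z'\in zu\fg_m$, with $u\in\fb_0\cap U_{i'}$. Then $W(zu)\in\gamma_{m+1}\cap U_{i'}$, so Lemma \ref{lem:sub} gives $z''\in\cX\cap zu(\fg_m\cap U_i)$. The function takes the same value at $z$, $z''$ and $z'$.
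\end{proof}

\subsection{The top layer}\label{sec:top}
Let $m\geq2$, and put
\[
\cK=\Big\{(\delta,\beta)\in L_m^\cA\times L_{m-1}^J:\sum_\alpha w_\alpha\delta_\alpha+\sum_j[\beta_j,\sigma_j]=0\Big\}.
\]
Choose a right-linear splitting of the surjection $\Omega_0^\cA\to I_0$ given by the $w_\alpha$, and use it to write $\vartheta(h)-1=\sum_\alpha w_\alpha c_\alpha(h)$ for $h\in F_0$. Let $(\delta,\beta)$ act on $\cB/\fg_m$ by
\begin{equation}\label{eq:action}
y_j\mapsto y_j\beta_j,\qquad x_\alpha\mapsto\Big(\delta_\alpha-\sum_jc_\alpha(g_jy_j)[\beta_j,\sigma_j]\Big)x_\alpha,
\end{equation}
where $g_jy_j$ is read in $F_0$. The change in $y_j$ multiplies $W$ by $\vartheta(g_jy_j)[\beta_j,\sigma_j]$ modulo $\gamma_{m+1}$. So the total change in $W$ is $\sum w_\alpha\delta_\alpha+\sum[\beta_j,\sigma_j]$. It follows that $\cK$ preserves $W$ modulo $\partial\fg_m$. It also preserves the uniform measure, and hence preserves $\mu$ by \eqref{eq:mu}. Two points of $\cX$ which are congruent modulo $\fg_{m-1}$ differ, modulo $\fg_m$, by a unique element of $\cK$.

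The $c_\alpha$ are continuous, uniformly in $W_0$ and $x^0$: if $\vartheta(h)-\vartheta(h')\in I_0\mathfrak a$ for an open two-sided ideal $\mathfrak a$, then $c_\alpha(h)-c_\alpha(h')\in\mathfrak a$. Hence a $\fg_m$-invariant function $f$ of level $i$ with $|f|\leq1$ decomposes as
\begin{equation}\label{eq:fourier}
f=\sum_\lambda f_\lambda,\qquad f_\lambda(\kappa z)=\lambda(\kappa)f_\lambda(z)\quad(\kappa\in\cK),
\end{equation}
where $\lambda$ runs over at most $C^{|\cA|+|J|}$ characters of $\cK$. Each $f_\lambda$ is $\fg_m$-invariant, bounded by $1$ and of level $i'$. Here $C$ and $i'$ depend only on $F_0,\chi,\cT,m$ and $i$.

A \emph{cut} is a partition $J=J'\sqcup J''$ in which both parts contain all types. Take two copies $V',V''$ of $V$, and place $\sigma_j$ in $V'$ for $j\in J'$ and in $V''$ for $j\in J''$. Consider the equation defining $\cK$ in the free Lie algebra on $V'\oplus V''$. A solution is \emph{mixed} if all terms of each $\delta_\alpha$ and each $\beta_j\otimes\sigma_j$ have positive degree in both $V'$ and $V''$. Identifying the two copies of $V$ maps the mixed solutions to $\cK$. For $m=2$, the elements of $\cK$ with $\delta=0$ and $\beta_j\in\ZZ_p\sigma_j$ are called \emph{framings}.

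\begin{lemma}\label{lem:mixed}
Let $J=J_1\sqcup J_2\sqcup J_3$, where each part contains all types. Then $\cK$ is generated by the images of the mixed solutions for the cuts $(J_1,J_2\cup J_3)$ and $(J_1\cup J_2,J_3)$, together with the framings if $m=2$.
\end{lemma}

\begin{proof}
Let $\cK'$ be the subgroup they generate. Let $Q$ be the kernel of the bracket $L_{m-1}\otimes V\to L_m$, which is surjective. We claim that $Q$ is generated by the image of the mixed part of the corresponding kernel for $V'\oplus V''$, together with the elements $h\sigma_t\otimes h\sigma_t$, $h\in F_0$, if $m=2$. By compactness we may replace $F_0$ by a finite quotient, so that $V$ has a finite $\ZZ_p$-basis $\{h\sigma_t\}$. Then $Q$ is graded by multidegree. A homogeneous element which involves at least two basis vectors lifts to a mixed one: place one of these vectors in $V'$ and the others in $V''$. A multidegree involving just one basis vector occurs only for $m=2$. This proves the claim.

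Let $(\delta,\beta)\in\cK$. The bracket of $\sum_j\beta_j\otimes\sigma_j$ lies in $I_0L_m$, so this element lies in $Q+I_0(L_{m-1}\otimes V)$. As $V$ is free, each class modulo $I_0(L_{m-1}\otimes V)$ has a unique representative $\sum_tB_t\otimes\sigma_t$, and the same holds for $V'\oplus V''$. The claim therefore gives an element of $\cK'$ with the same sums $\sum_{t(j)=t}\beta_j$. So we may assume that these sums vanish.

Suppose that $j,j'$ have the same type and lie on the same side of one of the two cuts. Any element with $\beta_j=-\beta_{j'}$ and all other entries zero lies in $\cK'$: write $\beta_j$ in the generators of the other side. Such pairs connect all indices of a given type, so we may assume that $\beta=0$.

Finally, $L_m$ embeds in the free $\Omega_0$-module $V^{\otimes m}$, and $I_0$ is free. So $I_0\otimes_{\Omega_0}L_m\to L_m$ is injective, and $\delta$ lies in $\ker(\Omega_0^\cA\to I_0)\otimes_{\Omega_0}L_m$. The mixed Lie elements of degree $m$ map onto $L_m$, so $\delta$ lifts to a mixed solution.
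\end{proof}

We shall also use the \emph{free model}, in which there is no equation. Here $\cX=\cB$, all the groups $\partial\fb$ are taken to be trivial, $\mu$ is uniform, and $\cK=L_m^\cA\times L_{m-1}^J$ acts by translation. Lemmas \ref{lem:cont} and \ref{lem:mixed} and the decomposition \eqref{eq:fourier} are immediate in this case.

\section{Proof of Theorem \ref{thm:count}}
Let $S$ be a finite set of places containing the archimedean places, the places dividing $|G|$ and the exceptions allowed in Theorem \ref{thm:count}. We assume that $\mathcal O_S$ has trivial class group, and that an $S$-unit which is a $p$th power at all places of $S$ is a $p$th power. This holds for all sufficiently large $S$. Implied constants may depend on $k$, $G$ and $S$. Put
\[
\Sigma=\{v\notin S:q_v\equiv1\bmod p\}.
\]

\subsection{Presentations}
Let $\Gamma$ and $\Gamma_w$ be the maximal pro-$p$ quotients of $\Gal(\bar k/k)$ and $\Gal(\bar k_w/k_w)$. For $S\subseteq T\subseteq S\cup\Sigma$, let $\Gamma_T$ be the maximal quotient of $\Gamma$ unramified outside $T$. Let $\chi\colon\Gamma\to1+p\ZZ_p$ be the pro-$p$ part of the cyclotomic character.

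For $w\in S$, fix a minimal presentation $F_w\to\Gamma_w$ with a basis of $F_w$ and a relator $r_w$, where $r_w=1$ if $\Gamma_w$ is free. For $v\in\Sigma$, let $F_v$ be free on $\sigma_v$ and $y_v$. These map to a generator of inertia and a Frobenius element, and the relator is $r_v=[y_v,\sigma_v]_\chi$.

The $\Gamma_w$ with $w\in S$ generate $\Gamma_S$. Among the basis elements of these $F_w$, choose a subset which gives a minimal generating set of $\Gamma_S$. Its members and the $\sigma_v$, $v\in\Sigma$, are called \emph{letters}. All other basis elements, including the $y_v$, are called \emph{coordinates}. Let $\bF$ be the free pro-$p$ group on the letters.

A \emph{marking} consists of a choice of the decomposition maps $F_w\to\Gamma$, for $w\in S\cup\Sigma$, and a lift $z_\alpha\in\bF$ of the image of each coordinate under the resulting map $\bF\to\Gamma$. By Shafarevich's formula for the generator rank and our choice of $S$, the map $\bF\to\Gamma$ is a minimal presentation. Its kernel $R$ is normally generated by the $r_w$, because $\HH^2(\Gamma,\FF_p)$ injects into $\bigoplus_w\HH^2(\Gamma_w,\FF_p)$. For these facts see \cite[Ch.~10, 11]{Koch}.

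Let $\cN_v$ be the normal closure of $\sigma_v$ in $\bF$, and let $\bF_T$ be the quotient of $\bF$ by all $\cN_v$ with $v\notin T$. The \emph{restriction} of a marking to $T$ consists of the induced map $\bF_T\to\Gamma_T$ and the images in $\bF_T$ of the coordinates at the places of $T$.

If $d=1$, put $W=\prod_wr_w$, with the places of $S$ first and the others in order of increasing norm. This is a word in the coordinates, with the letters as coefficients. If $d>1$, we impose no equation and use the free model throughout.

\begin{lemma}\label{lem:exact}
Let $d=1$. Every marking with $W(z)\in R^p[R,\bF]$ is a regular point of $W$. For a suitable choice of the relators $r_w$, $w\in S$, there is a marking with $W(z)=1$.
\end{lemma}

\begin{proof}
The derivatives of $r_w$ with respect to the basis of $F_w$ generate the ideal $I_w$ attached to $(F_w,\chi)$. For real $w$ this is clear. For finite $w$ and a finite $\Gamma_w$-module $E$ of $p$-power order, $\HH^2(\Gamma_w,E)$ is the quotient of $E$ by the images of these derivatives, and it equals $E/I_wE$ by local duality. This proves the assertion in $\ZZ_p[[\Gamma_w]]$, and Nakayama's lemma lifts it to $\ZZ_p[[F_w]]$.

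Hence the partial derivatives of $W$ in all letters and coordinates span $I/I\fM$. If $W(z)\in R^p[R,\bF]$, then the Fox derivatives of the element $W(z)\in\bF$ lie in $\fM^2$. By the chain rule, the partial derivatives in the letters then lie in the span of those in the coordinates. So $z$ is regular.

For $c\in\ZZ_p$ and any normal $A\subseteq\ker\chi$ containing $r_v$, we have
\begin{equation}\label{eq:scale}
[y_v,\sigma_v^c]_\chi=(r_v\sigma_v)^c\sigma_v^{-c}\equiv r_v^c\pmod{[\bF,A]_\chi}.
\end{equation}
So we may raise any $r_w$ to a unit power modulo $[\bF,R]_\chi$, by changing the relator if $w\in S$ and by changing $\sigma_w$ otherwise. Fix an isomorphism $\FF_p\cong\mu_p$. Scale each $r_w$ so that, under transgression, evaluation at $r_w$ is the local invariant on $\HH^2(\Gamma_w,\FF_p)$. As $\HH^2(\Gamma,\FF_p)$ is dual to $R/R^p[R,\bF]$, the reciprocity law gives $W(z)\in R^p[R,\bF]$.

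The abelian group $R/[\bF,R]_\chi$ is generated by the $r_w$, and in it $W(z)=\sum_wpc_wr_w$ for some $c_w\in\ZZ_p$. After scaling $r_w$ by $1-pc_w$, we have $W(z)\in[\bF,R]_\chi$. Multiplying the coordinates by elements of $R$ keeps $W$ in $R^p[R,\bF]$, so Lemma \ref{lem:sub} applies to the box $\prod_\alpha R$. It gives a marking with $W=1$.
\end{proof}

We now make the marking random. If $d=1$, start from the marking of Lemma \ref{lem:exact}. If $d>1$, fix the restriction to $S$ and a generator $\zeta$ of $\ZZ_p(1)$. For each $v\in\Sigma$, choose independently a uniform place of $\bar k$ above $v$, and let $\sigma_v$ have tame character $\zeta$.

Let $\cN_\Sigma=\ker(\bF\to\bF_S)$. Consider parameters $u_w\in\cN_\Sigma$ and $\rho_\alpha\in R\cap\cN_\Sigma$ at the places of $S$, and $u_v\in\bF$, $\rho_v\in R$ and $\theta_v\in\ZZ_p$ for $v\in\Sigma$. At $w\in S$, replace each letter $s$ by $u_wsu_w^{-1}$ and each coordinate $z_\alpha$ by $u_wz_\alpha\rho_\alpha u_w^{-1}$. At $v\in\Sigma$, make the replacement
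\[
\sigma_v\mapsto u_v*\sigma_v,\qquad y_v\mapsto u_vy_v\rho_v\sigma_v^{\theta_v}u_v^{-1}.
\]
The new letters are again a basis of $\bF$. Writing everything in this basis gives a new marking, with the same restriction to $S$. If $d>1$, this preserves the distribution of the places and the normalisation of the $\sigma_v$.

\begin{lemma}\label{lem:random}
There is a probability measure on the parameters with the following properties. If $d>1$, it is the uniform measure.
\begin{enumerate}
\item If $d=1$, the new marking has $W=1$ almost surely.
\item The measure is invariant under translation of each $\theta_v$.
\item For $v\in\Sigma$, the pair $(u_v,\rho_v)$ modulo $\cN_v$ is uniform, and is independent of the parameters at the other places modulo $\cN_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the case $d=1$ needs proof. For an open normal subgroup $U\subseteq\bF$, condition the uniform measure on the event $W\in U$, which has positive probability. We show that this measure satisfies (2) and (3). A weak limit as $U$ shrinks then has all three properties. Property (2) holds as $W$ does not depend on $\theta_v$.

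Fix $v$, and put $A=R\cap\cN_v$ and $A'=[R,\cN_v][\bF,A]_\chi$. Multiply each $u_w$, $w\neq v$, on the left by a uniform $\nu_w\in\cN_v$. Then multiply all the parameters $\rho$ by uniform elements of $A$. These operations preserve the uniform measure and do not change the parameters modulo $\cN_v$. Modulo $[\bF,A]_\chi$, the first multiplies $W$ by $\prod_w[\nu_w,r_w]$. This is a homomorphism in $(\nu_w)$, and it maps onto $A'/[\bF,A]_\chi$ because the $r_w$ normally generate $R$. All our markings have $W\in R^p[R,\bF]$, so Lemma \ref{lem:sub} applies to the second operation. Together they make $W$ uniform on its coset modulo $A'$.

By \eqref{eq:tame} and \eqref{eq:scale}, the class of $r_v$ modulo $A'$ does not depend on $(u_v,\rho_v,\theta_v)$. Hence the probability that $W\in U$, given all parameters modulo $\cN_v$, does not depend on the parameters at $v$. This gives (3).
\end{proof}

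From now on the marking is random with this distribution. By (3), given the restriction to any set $T\not\ni v$, the image of $y_v$ in $\bF_T$ is a uniform lift of a uniform conjugate of $\Frob_v\in\Gamma_T$.

\subsection{Equidistribution}
Let $Y$ be large, and put
\[
Y_0=\exp((\log\log Y)^2),\qquad\eta=\exp(-(\log\log Y)^{3/2}).
\]
A \emph{range} is the set of $v\in\Sigma$ with $q_v$ in an interval $(Y_0(1+\eta)^i,Y_0(1+\eta)^{i+1}]\subseteq(Y_0,2Y]$. A quantity is \emph{moderate} if it is at most $(\log Y)^{O(1)}$. It is \emph{negligible} if it is $O_C((\log Y)^{-C})$ for every $C$. Negligible quantities remain so after multiplication by moderate ones, and after taking square roots.

Let $T$ consist of $S$ and $O(\log\log Y)$ primes of $\Sigma$ of norm at most $2Y$. Lemma \ref{lem:cheb} has the following consequence.
\begin{itemize}
\item[(C)] For a range $\cP$, the number $1/|\cP|$ is negligible. If $L\supseteq k(\mu_p)$ is Galois over $k$, of moderate degree and unramified outside $T$, then the Frobenius classes of the $v\in\cP$ are equidistributed in $\Gal(L/k(\mu_p))$, with negligible error.
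\end{itemize}

Let $F_0$ be obtained from $\bF_S$ by adjoining a bounded number of free generators. Let $\pi\colon\bF_T\to F_0$ be a surjection which fixes the letters at $S$, and sends each $\sigma_v$ to one of the new generators or to $1$. The restriction of the marking to $T$ gives, through $\pi$, a word $W_0$ and a point $x^0$ as in \S\ref{sec:model}. Here $\cA$ is the set of coordinates at the places of $T$.

Let $J$ be of bounded size, with types as in \S\ref{sec:model}. Let $\cP_j$, $j\in J$, be distinct ranges which do not meet $T$. For $\bv\in\prod_j\cP_j$, extend $\pi$ by $\sigma_{v_j}\mapsto\sigma_j$. The restriction of the marking to $T\cup\bv$ then gives a point $z(\bv)\in\cX$. The order of the factors of $W$ does not depend on $\bv$. Let $\EE$ denote the average over $\bv$ and over the marking, conditional on its restriction to $T$.

\begin{proposition}\label{prop:equi}
Let $m\geq1$, and suppose that each type occurs at least $3^{m-1}$ times in $J$. Let $f$ be a function on $\cB$ of bounded level and of degree at most $m$, with $|f|\leq1$. Then $\EE f(z(\bv))-\int f\,d\mu$ is negligible, uniformly in all the data.
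\end{proposition}

We first treat $m=1$ and $|J|=1$, in two cases. We write $\cP,v,y,\sigma,g$ without the index $j$. By Lemma \ref{lem:cont}, we may take $f$ to be a function of $(y,D)\in F_0\times V^\cA$.

\subsection{One prime, Case 1: $d=1$}
The rank of $\bF_T$ is $\dim\mathcal O_T^*/\mathcal O_T^{*p}=|T|$, while $\sum_{w\in T}\dim k_w^*/k_w^{*p}=2|T|$. So there are exactly $|T|$ coordinates. By regularity, the derivatives $\mathbf w_\alpha\in\ZZ_p[[\bF_T]]$ of $W$ therefore form a \emph{basis} of the ideal $I$ of $\ZZ_p[[\bF_T]]$. Write $\vartheta(h)-1=\sum_\alpha\mathbf w_\alpha\mathbf c_\alpha(h)$ for $h\in\bF_T$. Equation \eqref{eq:linear} holds already over $\bF_T$, where it has a unique solution:
\[
D_\alpha=-\mathbf c_\alpha(gyg^{-1})\,g\sigma.
\]
Thus $D$ is determined by the element $y\in\bF_T$.

We have $\mathbf c(hh')=\mathbf c(h)\vartheta(h')+\mathbf c(h')$. So $h\mapsto(\pi h,\pi\mathbf c(h))$ is a homomorphism from $\bF_T$ to $F_0\ltimes\Omega_0^\cA$. The relation module sequence \cite[\S5.6]{NSW}, twisted by $\vartheta$, reads
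\[
0\to(\ker\pi)^{\mathrm{ab}}\to\Omega_0^\cA\to I_0\to0.
\]
It shows that the image of this homomorphism consists of all $(h,c)$ with $\sum w_\alpha c_\alpha=\vartheta(h)-1$. Hence a uniform $y\in\bF_T$ would give exactly the measure $\mu$ modulo $\fg_1$.

Since $f$ has bounded level, $f(z(v))$ depends only on the image of $y$ in a quotient of $\bF_T$ of order $O(1)^{|T|}$, which is moderate. By Lemma \ref{lem:random}(3) and (C), this image is uniform up to a negligible error. This proves the result in Case 1.

\subsection{One prime, Case 2: $d>1$}
Now $\mu$ is uniform. After a Fourier expansion with a moderate number of terms, we may assume that $f=f_0(y)\psi(D)$ for a character $\psi$. If $\psi=1$, use Lemma \ref{lem:random}(3) and (C). So let $\psi\neq1$. We must show that $\EE f$ is negligible.

Let $E$ be the quotient of $V=\Omega_0\sigma$ by the largest submodule $V_1$ with $\psi(V_1^\cA)=1$, and let $e_0\in E$ be the image of $\sigma$. Then $E$ has bounded order, and $\psi$ is non-trivial on $E_1^\cA$ for each non-zero submodule $E_1\subseteq E$. View $E$ as an $\bF$-module through $\pi$. For $v\in\Sigma\smallsetminus T$ and $x\in E$, let $c_{v,x}\in Z^1(\bF,E)$ send $\sigma_v$ to $x$ and the other letters to $0$. The image of $D_\alpha$ in $E$ is $c_{v,e_0}(z_\alpha)$.

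Multiply the $\rho_\alpha$, $\alpha\in\cA$, by uniform elements of $R\cap\cN_v$. This shifts each $D_\alpha$ by a uniform element of the submodule $c_{v,e_0}(R\cap\cN_v)$, which contains $(R-1)E$ and $(\vartheta(y_v)-1)e_0$. So we may assume that $E$ is a $\Gamma$-module, and may restrict to the event
\begin{equation}\label{eq:fixed}
\vartheta(y_v)e_0=e_0.
\end{equation}

A cocycle on $\bF_T$ can be prescribed freely on the letters. Hence there are unique characters $\psi_w$ of $Z^1(F_w,E)$, $w\in T$, whose product is trivial on $Z^1(\bF_T,E)$ and is given by $\psi$ on the families which vanish on all letters. Multiplying $u_w$ by a uniform element of $\cN_v$ multiplies $\psi(D)$ by the value of $\psi_w$ on a uniform coboundary. So we may also assume that each $\psi_w$ is trivial on coboundaries.

For every $v\in\Sigma\smallsetminus T$, define a character of $\HH^1(F_v,E)$ by
\[
\psi_v(c)=\prod_{w\in T}\psi_w(c_{v,c(\sigma_v)})^{-1}.
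\]
It is trivial on unramified classes. Put $\psi_v=1$ at the places outside $S\cup\Sigma$. By construction, the product of all the $\psi_w$ is trivial on $Z^1(\bF,E)$. Restrict $\psi_w$ to the subgroup $\HH^1(k_w,E)=\HH^1(\Gamma_w,E)$. By the Poitou--Tate sequence \cite[8.6.10]{NSW}, these restrictions are given by local pairing with a class $\xi\in\HH^1(k,E^D)$, where $E^D=\Hom(E,\mu_{p^\infty})$. The class $\xi$ is unramified outside $T$.

Let $L$ be the compositum of $k(\mu_p)$ with the maximal pro-$p$ extension of $k$. The central subgroup of order $d$ in $\Gal(L/k)$ acts on $E^D$ by a non-trivial character, so $\HH^1(L/k,E^D)=0$. The same holds for the finite Galois subextensions which contain $\mu_p$ and split $E^D$. By the Chebotarev density theorem, a class in $\HH^1(k,E^D)$ is therefore determined by its restrictions to almost all places. In particular $\Sha^2(k,E)=0$, by duality. It also follows that $\xi$ depends only on the restriction of the marking to the complement of $\cP$. We now condition on this restriction.

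We claim that $\xi\neq0$. Let $c_w\in Z^1(F_w,E)$ be arbitrary for $w\in T$, and put $c_v=0$ for $v\notin T$. As $\mu_p\not\subset k$, the group $\Gamma$ has cohomological dimension $2$ and $\HH^2(\Gamma,\FF_p)=\bigoplus_w\HH^2(\Gamma_w,\FF_p)$; see \cite[\S10.4]{NSW}. So $R^{\mathrm{ab}}$ is a free $\ZZ_p[[\Gamma]]$-module on the non-trivial $r_w$. There is therefore an equivariant homomorphism $R\to E$ with $r_w\mapsto c_w(r_w)$. Its transgression is locally trivial, hence zero, so it extends to some $c\in Z^1(\bF,E)$. Each $c_w-c|_{F_w}$ is then a cocycle on $\Gamma_w$. If $\xi=0$, we obtain $\prod_w\psi_w(c_w)=\prod_w\psi_w(c)=1$, contrary to $\psi\neq1$. This proves the claim.

If \eqref{eq:fixed} holds, then $c_{v,e_0}$ restricts to a cocycle on $\Gamma_v$. The formula for the local pairing at a tame place gives
\[
\psi(D)=\psi_v(c_{v,e_0})^{-1}=\xi(\Frob_v)(e_0)^{\pm1},
\]
where $\zeta$ is used to embed $\mu_{p^\infty}$ in $\CC^*$ and the sign is fixed. By (C), up to a negligible error, $\EE f$ is the mean over $\gamma\in\Gal(\bar k/k(\mu_p))$ of $f_1(\gamma)\xi(\gamma)(e_0)^{\pm1}$, for a function $f_1$ which factors through $\Gamma$. The restriction of $\xi$ to $\Gal(\bar k/L)$ is a homomorphism onto a non-zero submodule of $E^D$. As $e_0$ generates $E$, there is $\tau\in\Gal(\bar k/L)$ with $\xi(\tau)(e_0)\neq1$. The substitution $\gamma\mapsto\tau\gamma$ shows that the mean is zero. This completes Case 2.

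\subsection{Completion of the proof of Proposition \ref{prop:equi}}
Let $m=1$ and let $J$ be arbitrary. Then $D=\sum_jD^{(j)}$, where $(y_j,D^{(j)})$ is given by the restriction to $T\cup\{v_j\}$. Apply the result for one prime to each $v_j$ in turn. In doing so, add the earlier primes to $T$ and let $\pi$ send their letters to $1$. We find that the pairs $(y_j,D^{(j)})$ are independent and have their model distributions, up to a negligible error. The description of $\mu$ after \eqref{eq:linear} gives the result.

Now let $m\geq2$, and assume the result for $m-1$. By Lemma \ref{lem:cont} and \eqref{eq:fourier}, which has a moderate number of terms, we may assume that $f=f_\lambda$. If $\lambda=1$, then $f$ has degree at most $m-1$ and we are done. Let $\lambda\neq1$. Then $\int f\,d\mu=0$, and we must show that $\EE f$ is negligible.

If $\lambda$ is non-trivial on a framing, then $\EE f=0$ by Lemma \ref{lem:random}(2). Otherwise, split $J$ into three parts, each containing every type at least $3^{m-2}$ times. By Lemma \ref{lem:mixed}, one of the two cuts $J=J'\sqcup J''$ has a mixed solution $\tilde\kappa$ whose image $\kappa\in\cK$ satisfies $\lambda(\kappa)\neq1$. Write $\bv=(\bv',\bv'')$, and let $\bv^\dagger$ be an independent copy of $\bv'$. The Cauchy--Schwarz inequality gives
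\begin{equation}\label{eq:CS}
|\EE f(z(\bv))|^2\leq\EE\Big(f(z(\bv',\bv''))\overline{f(z(\bv^\dagger,\bv''))}\Big).
\end{equation}
The probability that $\bv'$ and $\bv^\dagger$ share a prime is negligible. Fix them, with no prime in common, and condition on the restriction to $T^+=T\cup\bv'\cup\bv^\dagger$.

Give the three tuples separate generators $\sigma_t',\sigma_t^\dagger,\sigma_t''$. Let $F_0^+$ be $F_0$ with the $\sigma_t'$ and $\sigma_t^\dagger$ adjoined. Consider the model over $F_0^+$ with index set $J''$ and new generators $\sigma_t''$. Denote its objects by $F^+,W^+,\cB^+,\cX^+,\mu^+$. Let $\cN''$ be the normal closure of the $\sigma_t''$ in $F^+$, and let $\cN^+$ be that of all three sets of generators. There are two maps $p_1,p_2\colon F^+\to F$ fixing $F_0$:
\[
p_1\colon(\sigma_t',\sigma_t^\dagger,\sigma_t'')\mapsto(\sigma_t,1,\sigma_t),\qquad p_2\colon(\sigma_t',\sigma_t^\dagger,\sigma_t'')\mapsto(1,\sigma_t,\sigma_t).
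\]
Forgetting the coordinates at $\bv^\dagger$, respectively $\bv'$, they induce maps $\cB^+\to\cB$ which take $\cX^+$ to $\cX$. The function averaged in \eqref{eq:CS} is $f^+=(f\circ p_1)\overline{(f\circ p_2)}$, which has bounded level. By the induction hypothesis, it is enough to prove the following two claims.

\emph{The function $f^+$ has degree at most $m-1$.} Take two points of $\cX^+$ whose coordinates agree modulo $\gamma_m(\cN'')$ at $T^+$ and modulo $\gamma_{m-1}(\cN'')$ at $J''$. Their images under $p_i$ differ by an element $\kappa_i\in\cK$ with $\beta_j=0$ for $j\in J'$. The maps $p_1,p_2$ agree modulo $\cN$. So they induce the same map from $(\cN'')^{\mathrm{ab}}$ to $V$, and hence the same map on each lower central quotient of $\cN''$. By \eqref{eq:action} we get $\kappa_1=\kappa_2$, and the two values of $\lambda$ cancel.

\emph{We have $\int f^+d\mu^+=0$.} Write $\gamma_i^+=\gamma_i(\cN^+)$. Let $\fh$ be the box with groups
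\[
\gamma_{m+1}^+\cap\cN''\ \text{ at }T,\qquad\gamma_m^+\cap\cN''\ \text{ at }\bv'\cup\bv^\dagger,\qquad\gamma_m^+\ \text{ at }J''.
\]
Then $f^+$ is $\fh$-invariant. Since $\cN^+$ splits over $\cN''$, we have for $d=1$ that
\[
\partial\fh=[\gamma_m^+\cap\cN'',\cN^+]\,[\gamma_m^+,\cN'']=\gamma_{m+1}^+\cap\cN''.
\]
Write $\tilde\kappa$ in the generators $\sigma_t'$ and $\sigma_t''$, and let it act by the formula \eqref{eq:action}. As $\tilde\kappa$ is mixed, it moves the coordinates at $T^+$ by elements of $\cN''$. So it acts on $\cB^+/\fh$. It preserves the uniform measure, and for $d=1$ it preserves $W^+$ modulo $\partial\fh$. Hence it preserves $\mu^+$. Again because $\tilde\kappa$ is mixed, $p_2$ carries it to the identity, while $p_1$ carries it to $\kappa$. So it multiplies $f^+$ by $\lambda(\kappa)\neq1$, and the integral vanishes.\qed

\subsection{The counting function}\label{sec:counting}
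Put $Y=X^{1/a}$ and $b=b_\cL$, and write $G=P\times P'$. A \emph{configuration} is a pair $(e,\varphi')$ of continuous surjections $e\colon\bF\to P$ and $\varphi'\colon\Gal(\bar k/k)\to P'$. The set of configurations does not depend on the marking. For every marking, the $G$-extensions correspond to the configurations for which $e$ kills all the $r_w$. So $N(X)$ is the sum, over all configurations, of the probability that the configuration defines an extension counted by $N(X)$.

Write $t_v=e(\sigma_v)$. Let $\fn$ be the product of the $v\in\Sigma$ with $t_v\in\cC$ at which $\varphi'$ is unramified. Let $\fm$ be the product of the other $v\notin S$ for which $t_v\neq1$ or $\varphi'$ is ramified. An extension with discriminant at most $X$ has
\begin{equation}\label{eq:size}
|\fm|^{1+1/a}|\fn|\leq Y.
\end{equation}
The bound for generator ranks, applied to each prime dividing $|G|$, shows that there are $\ll C^{\omega(\fm\fn)}$ configurations with given $\fm$ and $\fn$, for some constant $C$. So there are $Y(\log Y)^{O(1)}$ configurations satisfying \eqref{eq:size}. If $C_0$ is a large constant, then all but $O(Y/(\log Y)^2)$ of them have the following properties:
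\begin{itemize}
\item $\omega(\fm\fn)\leq C_0\log\log Y$ and $|\fm|\leq(\log Y)^{C_0}$;
\item no range contains two prime factors of $\fn$.
\end{itemize}
The first follows from Lemma \ref{lem:mult}(1) and Rankin's trick. The second follows as $\sum1/(q_vq_{v'})$, over pairs in a common range, is negligible. Since $b>0$, we may discard the exceptions.

Call a prime \emph{large} if $q_v>Y_0$. Group the remaining configurations into \emph{cells}, by letting each large prime factor of $\fn$ move in its range while keeping its value $t_v$. Within a cell, $\log|\fn|$ varies by a negligible amount. So the cells which straddle a given bound $|\fn|\leq Y'$, with $Y'\asymp Y$, contain $O(Y/(\log Y)^2)$ configurations.

Fix $i$ such that the $i$th term of the lower $p$-central series of $P$ is trivial, and put $s=3^{i-1}$. For a given cell, let $\cT$ be the set of $t\in\cC$ such that $t=t_v$ for more than $s$ large primes $v$. Let $H$ be the normal closure of $\cT$ in $P$.

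Suppose that $\cT\neq\emptyset$. Choose $s$ ranges of the cell of each type $t\in\cT$, to serve as the $\cP_j$, and fix the other primes. Let $T$ consist of $S$ and those fixed primes with $t_v\neq1$. Let $F_0$ have one new generator $\tau_g$ for each value $g=t_v$ with $v\in T\smallsetminus S$, and put $\pi(\sigma_v)=\tau_{t_v}$. Then $e$ factors through a map $e\colon F\to P$ with $e(\tau_g)=g$ and $e(\sigma_t)=t$. There are finitely many possibilities for the pair $(F,e)$.

Put $A=\cN\cap\ker e$. As $t^p=1$ for $t\in\cT$, the group $\fb=A^\cA\times(\ker e)^J$ is a box. Its boundary $\partial\fb$ depends only on $(F,e)$. Let $\rho\in P^\cA\times P^J$ satisfy $\rho_\alpha\equiv e(x^0_\alpha)\bmod H$ for $\alpha\in\cA$, and let $\tilde\rho\in\cB$ be a lift of $\rho$. Since $\fg_i\subseteq U_i$, Proposition \ref{prop:equi} applies with $m=i$. By \eqref{eq:mu}, the probability that $e(z(\bv))=\rho$ is, up to a negligible error,
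\begin{equation}\label{eq:prob}
\frac{[\partial\fb_0:\partial\fb]}{|H|^{|\cA|}|P|^{|J|}}\quad\text{if }W(\tilde\rho)\in\partial\fb,\qquad\text{and }0\text{ otherwise}.
\end{equation}
No other $\rho$ can occur. If $d>1$, the numerator is $1$ and the condition on $W$ is omitted. The number of $\rho$ is moderate, so the errors contribute $O(Y/(\log Y)^2)$ in total.

\subsection{An upper bound}

\begin{lemma}\label{lem:upper}
The cells with $\cT\neq\cC$ contribute $o(Y(\log Y)^{b-1})$ to $N(X)$. For $Z\geq1$, the cells with $\cT=\cC$ and $|\fm|>Z$ contribute
\[\ll(Z^{-1/(2a)}+o(1))Y(\log Y)^{b-1}.\]
\end{lemma}

\begin{proof}
Fix $\cT$. Write $\fn=\fn_1\fn_2$, where $\fn_1$ collects the primes with $t_v\in\cT$, and put $\fd=\fm\fn_2$. Fix $\fd$, $\varphi'$ and the values of $e$ on the letters at $S$ and $\fd$. Condition on the restriction of the marking to $S$ and the primes of $\Sigma$ dividing $\fd$. These data decide whether $e$ induces a surjection $\bar\varphi\colon\Gamma\to P/H$, and they determine $\bar\varphi$. If it does not, the contribution is zero.

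For $v\in\Sigma$ prime to $\fd$, let $h(v,t)$ be the probability that $(t,x)\in\cL$, where $x$ is uniform in the preimage in $P$ of the conjugacy class of $\bar\varphi(\Frob_v)$. By (C), its average over a range is $\#\{x:(t,x)\in\cL\}/|P|$, up to a negligible error.

Drop the condition on $W$ in \eqref{eq:prob}, and sum over those $\rho$ with $(t_v,\rho_v)\in\cL$ for all $v\mid\fn_1$. By Lemma \ref{lem:random}(3), the elements $e(y_v)\bmod H$, for $v\mid\fn_1$, are independent and uniform in their conjugacy classes. So, apart from the errors already estimated, a cell contributes
\[
\ll\sum_{\text{configurations in the cell}}\ \prod_{v\mid\fn_1}h(v,t_v).
\]
This also holds, trivially, if $\cT=\emptyset$.

Put $h(v)=\sum_{t\in\cT}h(v,t)$, and $h(v)=0$ at the remaining places. The field cut out by $\bar\varphi$ is linearly disjoint from $k(\mu_p)$, so $h$ has mean $b_\cT=|\cL\cap(\cT\times P)|/(d|P|)$. Apply Lemma \ref{lem:cheb} to the primes beyond a fixed power of $\log(2|\fd|)$, and bound the others trivially. Lemma \ref{lem:mult}(1) then gives
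\begin{equation}\label{eq:n1}
\sum_{|\fn_1|\leq x}h(\fn_1)\ll x(\log2x)^{b_\cT-1}(\log\log100|\fd|)^{O(1)}.
\end{equation}
If $\cT=\cC$, then $\fd=\fm$ and $b_\cT=b$. Take $x=2Y|\fm|^{-1-1/a}$ and sum over $Z<|\fm|\leq(\log Y)^{C_0}$ with weight $C^{\omega(\fm)}$. This gives the second assertion.

If $\cT\neq\cC$, then $b_\cT<b$, because $\cC\times\{1\}\subseteq\cL$. The ideal $\fn_2$ has at most $s|\cC|$ large prime factors. So for any $\epsilon>0$, the weight $C^{\omega(\fn_2)}$ is $\ll_\epsilon$ the multiplicative function which equals $\epsilon$ at large primes and $C$ at the others. By Lemma \ref{lem:mult}(1),
\[
\sum_{|\fn_2|\leq u}C^{\omega(\fn_2)}\ll_\epsilon u(\log2u)^{\epsilon-1}(\log\log Y)^{O(1)}.
\]
Combine this with \eqref{eq:n1} over dyadic intervals for $|\fn_2|$, and sum over $\fm$. The result is $\ll_\epsilon Y(\log Y)^{b_\cT+2\epsilon-1}$, which suffices.
\end{proof}

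\subsection{The main term}
Let $N_S(X)$ count those extensions in $N(X)$ which have $\fm=1$.

\begin{lemma}\label{lem:main}
We have $N_S(X)=(c_S+o(1))Y(\log Y)^{b-1}$ for some $c_S\geq0$. If some $G$-extension which is unramified outside $S$ satisfies all the local conditions, then $c_S>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:upper} we need only consider cells with $\cT=\cC$. Then $H=\langle\cC\rangle$, and $F$ is obtained from $\bF_S$ by adjoining $\tau_t$ and $\sigma_t$ for all $t\in\cC$. Let $x^S$ be the coordinates of the restriction of the marking to $S$. Recall that this restriction is not random.

Fix $\varphi'$, the restriction $e_S$ of $e$ to $\bF_S$, and the values $\rho_S$ of $e$ on the coordinates at $S$. There are finitely many such triples. A triple can contribute only if it has the following properties:
\begin{itemize}
\item $e_S$ maps onto $P/H$, and $\rho_S\equiv e_S(x^S)\bmod H$;
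\item for each $w\in S$, the values $(e_S,\rho_S)$ kill $r_w$ and, together with $\varphi'$, define an element of $\Lambda_w$.
\end{itemize}
Such a triple determines $e\colon F\to P$ and a surjection $\bar\varphi\colon\Gamma_S\to P/H$. It also determines the part $\Delta_S$ of the discriminant at $S$. The conditions which remain are
\[
|\fn|\leq Y\Delta_S^{-1/a},\qquad(t_v,\rho_v)\in\cL\ \text{ for all }v\mid\fn.
\]

For $d=1$, we now split the condition $W(\tilde\rho)\in\partial\fb$ into local terms. Consider the finite abelian group
\[
\mathcal Z=(A\cap\partial\fb_0)/\partial\fb.
\]
For a commuting pair $(t,x)\in\cC\times P$, let $\{t,x\}\in\mathcal Z$ be the class of $[\tilde x,\sigma_t]_\chi$, where $\tilde x\in F$ lifts $x$. It does not depend on the lift, by \eqref{eq:tame}. Let $\iota\in\mathcal Z$ be the class of $\prod_{w\in S}r_w$, evaluated at a lift of $\rho_S$ which is congruent to $x^S$ modulo $\cN$. Such a lift is unique modulo $A$. The derivatives of the $r_w$ lie in $I$, so the value lies in $[F,\cN]_\chi$ and is well defined modulo $[F,A]_\chi$.

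Let $\phi$ be the endomorphism of $F$ which sends $\tau_t$ to $\sigma_t$ and fixes the other generators. For each $f\in F$, the element $f^{-1}\phi(f)$ lies in $\ker e\cap\ker\chi$, so it commutes with every $\sigma_t$ modulo $\partial\fb$. Thus $\phi$ acts trivially on $\cN/\partial\fb$. Applying $\phi$ to $W(\tilde\rho)\in\cN$, factor by factor, gives
\[
W(\tilde\rho)\equiv\iota\prod_{v\mid\fn}\{t_v,\rho_v\}\pmod{\partial\fb}.
\]
If $d>1$, take $\mathcal Z$ to be trivial.

Detect the vanishing of this product with the characters $\psi$ of $\mathcal Z$. For $v\in\Sigma$, let $h_\psi(v,t)$ be the mean of the function which is $\psi(\{t,x\})$ if $(t,x)\in\cL$, and $0$ otherwise. Here $x$ is uniform in the preimage of the class of $\bar\varphi(\Frob_v)$. Put $h_\psi(v)=\sum_{t\in\cC}h_\psi(v,t)$, and $h_\psi(v)=0$ for $v\notin\Sigma$.

Sum \eqref{eq:prob} over $\rho$ and average over the marking, as in the proof of Lemma \ref{lem:upper}. Then restore the discarded configurations, and the cells with $\cT\neq\cC$. Since $|h_\psi(v,t)|\leq h_1(v,t)\leq1$, the estimates of \S\ref{sec:counting} and of the proof of Lemma \ref{lem:upper} apply to these. We find that our triple contributes
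\[
c(e)\sum_\psi\psi(\iota)\sum_{|\fn|\leq Y\Delta_S^{-1/a}}h_\psi(\fn)+o(Y(\log Y)^{b-1}),
\]
where $\fn$ runs over squarefree ideals and $c(e)>0$.

The function $h_\psi(v)$ is a class function of $\Frob_v$ in a fixed extension, with mean
\[
\frac1{d|P|}\sum_{(t,x)\in\cL}\psi(\{t,x\}).
\]
Let $\mathcal Z_\cL\subseteq\mathcal Z$ be generated by the $\{t,x\}$ with $(t,x)\in\cL$. If $\psi$ is trivial on $\mathcal Z_\cL$, then $h_\psi=h_1\geq0$ and the mean is $b$. Otherwise the mean has real part less than $b$. By Lemma \ref{lem:mult}(2), the triple contributes $(c'+o(1))Y(\log Y)^{b-1}$, where $c'>0$ if $\iota\in\mathcal Z_\cL$ and $c'=0$ if not. This proves the first assertion.

Finally, a $G$-extension as in the second assertion gives a triple with $\rho_S=e_S(x^S)$. We may compute $\iota$ from the lift $x^S$ itself, and we find that $\iota=1$. Hence $c_S>0$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:count}]
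Let $S(Z)$ be the union of $S$ and the primes of norm at most $Z$. An extension counted by $N(X)$ but not by $N_{S(Z)}(X)$ has $|\fm|>Z$, where $\fm$ is formed with respect to $S$. Lemma \ref{lem:upper} for $S$ and Lemma \ref{lem:main} for $S(Z)$ give
\[
c_{S(Z)}\leq\liminf_{X\to\infty}\frac{N(X)}{Y(\log Y)^{b-1}}\leq\limsup_{X\to\infty}\frac{N(X)}{Y(\log Y)^{b-1}}\leq c_{S(Z)}+O(Z^{-1/(2a)}).
\]
Letting $Z\to\infty$ shows that the limit exists and is finite. If some $G$-extension satisfies all the local conditions, then it is unramified outside $S(Z)$ for large $Z$. So $c_{S(Z)}>0$, and the limit is positive.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB}
B. Alberts, A. Bucur, Counting number fields using multiple Dirichlet series. \texttt{arXiv:2602.23619}.

\bibitem{BE}
N. Boston, J. S. Ellenberg, Random pro-$p$ groups, braid groups, and random tame Galois groups. \emph{Groups Geom. Dyn.} \textbf{5} (2011), 265--280.

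\bibitem{CT}
Cureton, Thorner, A quasi-Riemann hypothesis for Dedekind zeta functions. Preprint (2026), \texttt{hexagon:2610.00200v2}.

\bibitem{DNTW}
A. Deopurkar, R. Newton, V. Thatte, R. Winter, The Hasse norm principle for $A_4$-quartic extensions of global function fields. \texttt{arXiv:2609.02444}.

\bibitem{DT}
N. M. Dunfield, W. P. Thurston, Finite covers of random $3$-manifolds. \emph{Invent. Math.} \textbf{166} (2006), 457--521.

\bibitem{HNP}
C. Frei, D. Loughran, R. Newton, The Hasse norm principle for abelian extensions. \emph{Amer. J. Math.} \textbf{140} (2018), 1639--1685.

\bibitem{Corr}
C. Frei, D. Loughran, R. Newton, The Hasse norm principle for abelian extensions -- corrigendum. arXiv preprint (2023).

\bibitem{FSW}
C. Frei, E. Sofos, M. Widmer, Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields. \texttt{arXiv:2610.18491}.

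\bibitem{FIMR}
J. B. Friedlander, H. Iwaniec, B. Mazur, K. Rubin, The spin of prime ideals. \emph{Invent. Math.} \textbf{193} (2013), 697--749.

\bibitem{KM}
J. Kl\"uners, G. Malle, Counting nilpotent Galois extensions. \emph{J. Reine Angew. Math.} \textbf{572} (2004), 1--26.

\bibitem{Koch}
H. Koch, \emph{Galois theory of $p$-extensions}. Springer, Berlin, 2002.

\bibitem{KP}
P. Koymans, C. Pagano, On Malle's conjecture for nilpotent groups. \emph{Trans. Amer. Math. Soc. Ser. B} \textbf{10} (2023), 310--354.

\bibitem{KR1}
P. Koymans, N. Rome, Weak approximation on the norm one torus. \texttt{arXiv:2211.05911}.

\bibitem{KR2}
P. Koymans, N. Rome, A note on the Hasse norm principle. \texttt{arXiv:2301.10136}.

\bibitem{LO}
J. C. Lagarias, A. M. Odlyzko, Effective versions of the Chebotarev density theorem. In \emph{Algebraic number fields}, Academic Press, London, 1977, 409--464.

\bibitem{Liu}
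B. Liu, Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis. \texttt{arXiv:2610.26835}.

\bibitem{LS}
D. Loughran, T. Santens, Malle's conjecture and Brauer groups of stacks. \texttt{arXiv:2412.04196}.

\bibitem{Mac}
A. Macedo, PhD thesis, University of Reading, 2021.

\bibitem{NSW}
J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}. Second edition, Springer, Berlin, 2008.

\bibitem{NV}
R. Newton, I. Varma, Counting $S_4$ and $S_5$ extensions satisfying the Hasse norm principle. Preprint.

\bibitem{OAI}
OpenAI, The Quasi-Riemann Hypothesis: a zero-free half-plane $\re s>7/8$. Preprint (2026).

\bibitem{Rome}
N. Rome, The Hasse norm principle for biquadratic extensions. \emph{J. Th\'eor. Nombres Bordeaux} \textbf{30} (2018), 947--964.

\bibitem{Smith}
A. Smith, $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture. \texttt{arXiv:1702.02325}.

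\bibitem{Sonn}
J. Sonn, Polynomials with roots in $\QQ_p$ for all $p$. \emph{Proc. Amer. Math. Soc.} \textbf{136} (2008), 1955--1960.

\bibitem{Ten}
G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}. Third edition, American Mathematical Society, Providence, RI, 2015.

\bibitem{Vos}
V. E. Voskresenski\u{\i}, \emph{Algebraic groups and their birational invariants}. American Mathematical Society, Providence, RI, 1998.

\end{thebibliography}
\end{document}
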